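\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
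\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Cohs}{\mathit{Coh}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Mcat}{M^{\mathrm{cat}}}
\newcommand{\Mdet}{M^{\mathrm{det}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\depth}{depth}

\begin{document}

\title[Moduli of slope-semistable sheaves]{Quasi-projective and proper moduli schemes of slope-semistable sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that slope-semistable sheaves with reflexive Seshadri graduations have a quasi-projective moduli space. This holds for pure sheaves on arbitrary projective schemes, in any characteristic and over a base. We then show that the functor of all slope-semistable sheaves is corepresented by a proper scheme, in which the previous space is open. An example on a K3 surface shows that this proper scheme need not be projective.
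\end{abstract}
\maketitle

\section{Introduction}

The functor of Gieseker-semistable sheaves on a projective scheme is corepresented by a projective scheme, in any characteristic \cite{Sim,LanB}. Much less is known for slope-semistability. Le Potier and Li \cite{LP,Li} used determinant line bundles to map families of slope-semistable sheaves on a complex surface to a projective scheme, see \cite[Chapter 8]{HL}. Greb and Toma \cite{GT} carried this over to smooth complex projective varieties of any dimension, and Pavel \cite{Pav} to pure sheaves on such varieties. For sheaves of dimension at least three both constructions are confined to weakly normal parameter spaces. None of the resulting spaces corepresents the moduli functor in general. In fact the stack of slope-semistable sheaves fails the criteria of \cite{AHLH} for a good moduli space, and for this reason the existence of a corepresenting scheme is described in \cite[Section 1]{Pav} as very unlikely.

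Pavel and Toma \cite{PT}, following analytic work of Buchdahl and Schumacher \cite{BS}, obtained moduli spaces by restricting the functor. They consider slope-semistable sheaves whose Seshadri graduation is reflexive, or locally free, and call these properties $(SR)$ and $(SLF)$. On a smooth projective variety in characteristic zero they prove that both properties are open and lead to separated good moduli spaces $M^{(SR)}$ and $M^{(SLF)}$. They show that $M^{(SLF)}$ is quasi-projective, whereas $M^{(SR)}$ is obtained only as an algebraic space.

In this paper we prove that $M^{(SR)}$ is quasi-projective, with no assumption on the characteristic or on the ambient projective scheme. We also show that the restriction to $(SR)$ is not needed in order to corepresent the functor.

\begin{thm}[Corollary \ref{cor:open}, Theorems \ref{thm:SR} and \ref{thm:cat}, Example \ref{ex:K3}]\label{thm:main}
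Let $S$ be a noetherian Nagata scheme, for instance a scheme of finite type over a field or over $\Z$. Let $X\to S$ be a projective morphism with a relatively ample line bundle, and let $P$ be a polynomial of degree $d\ge2$. Denote by $\Cohs^{\mu ss}_{X,P}$ the stack of slope-semistable pure sheaves with Hilbert polynomial $P$ on the fibres of $X\to S$.
\begin{enumerate}
\item The substack $\Cohs^{(SR)}_{X,P}$ of sheaves with property $(SR)$ is open. It has an adequate moduli space $M^{(SR)}_{X,P}$, which is a quasi-projective $S$-scheme. In characteristic zero this is a good moduli space.
\item There is a determinant line bundle on $\Cohs^{\mu ss}_{X,P}$ whose algebra of sections is finitely generated and defines a projective $S$-scheme $\Mdet_{X,P}$ containing $M^{(SR)}_{X,P}$ as an open subscheme.
\item The functor of all slope-semistable sheaves with Hilbert polynomial $P$ is corepresented, in the category of quasi-separated $S$-schemes, by a proper $S$-scheme $\Mcat_{X,P}$. The natural morphism $\Mcat_{X,P}\to\Mdet_{X,P}$ is an isomorphism over $M^{(SR)}_{X,P}$.
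\item The scheme $\Mcat_{X,P}$ need not be projective, even for torsion-free sheaves on a complex K3 surface.
\end{enumerate}
\end{thm}

In the setting of \cite{PT} it follows that the determinant line bundle considered there is ample on all of $M^{(SR)}$, see Corollary \ref{cor:PT}. Part (2) compactifies $M^{(SR)}$ with its own scheme structure; in dimension at least three, \cite[Section 5]{PT} embeds only the weak normalization of $M^{(SLF)}$ in the space of \cite{GT}.

The theorem is sharp in two respects. In positive characteristic one cannot replace ``adequate'' by ``good'', since closed points may have stabilizer $\GL_2$. In the example for (4), every semistable sheaf is slope-stable or has property $(SR)$. Thus quasi-projectivity can be lost merely by adding the non-reflexive stable sheaves to $M^{(SR)}$. We treat only integral polarizations, and we do not give a full description of the points outside $M^{(SR)}$.

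The proof does not use the existence theorem of \cite{AHLH}. As in \cite{LP,Li,GT,Pav,PT} we restrict sheaves to curves, and on curves we use the Kronecker modules and theta functions of \'Alvarez-C\'onsul and King \cite{AK}. In general no single curve avoids the singularities of all the sheaves. We therefore treat the equations of the curve as variables and extend the theta functions in the direction of these variables, which requires no normality of the stack. Zariski's Main Theorem then provides affine charts along the $(SR)$ locus. For (3) we construct a Stein factorization of an arbitrary morphism from the stack to a scheme of finite type. This builds on the idea of Pavel's equivariant Stein factorization \cite[Section 5]{Pav} and on Langton's elementary transformations \cite{Langton}.

\section{Properties of slope-semistable pure sheaves}\label{sec:properties}

We keep $S$, $X$, $P$ and $d$ as in Theorem \ref{thm:main}. The letter $k$ denotes an algebraically closed field, of any characteristic.

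For a $d$-dimensional coherent sheaf $E$ on a polarized projective $k$-scheme, the \emph{multiplicity} $r(E)$ and the \emph{slope} $\mu(E)$ are defined by
\[
\chi(E(m))=r(E)\Big(\frac{m^d}{d!}+\mu(E)\frac{m^{d-1}}{(d-1)!}+\cdots\Big).
\]
The sheaf is \emph{slope-semistable}, resp.\ \emph{slope-stable}, if it is pure and $\mu(F)\le\mu(E)$, resp.\ $\mu(F)<\mu(E)$, for all $F\subset E$ with $0<r(F)<r(E)$. We use the same terms for one-dimensional sheaves. A pure sheaf is \emph{reflexive} if it satisfies Serre's condition $S_2$. Every pure sheaf $E$ has a reflexive hull $E\subset E^H$, with $\dim(E^H/E)\le d-2$ \cite[Section 1.1]{HL}. If $E$ is slope-stable, so is $E^H$. For torsion-free sheaves on a smooth variety these are the usual notions of stability and reflexivity.

\begin{defn}[cf.\ \cite{PT}]
A \emph{Seshadri filtration} of a slope-semistable sheaf $E$ is a filtration whose factors are slope-stable of slope $\mu(E)$. The sum $\gr(E)$ of the factors is a \emph{Seshadri graduation}. The sheaf has \emph{property $(SR)$} if it has a reflexive Seshadri graduation. Two such sheaves are \emph{$S$-equivalent} if their graduations are isomorphic.
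\end{defn}

A sheaf with property $(SR)$ is reflexive. Its graduation does not depend on the filtration; this will follow from Proposition \ref{prop:Phi}.

\begin{rmk}\label{rmk:Rees}
A filtration of a sheaf $E$ gives a flat family over $\A^1$ which is constant with fibre $E$ away from the origin, and has the graded sheaf as central fibre. Suppose both sheaves are slope-semistable. Then the graded sheaf is a specialization of $E$ in $\Cohs^{\mu ss}_{X,P}$, and any morphism from this stack to a scheme takes the same value on the two sheaves.
\end{rmk}

We will use the following known results.
\begin{enumerate}
\item[(a)] Slope-semistability is open and bounded, so $\Cohs^{\mu ss}_{X,P}$ is an algebraic stack of finite type over $S$ with affine diagonal \cite[Section 2.3]{HL}, \cite[Theorem 4.4]{LanA}. The reflexive sheaves form an open substack \cite[12.2.1]{EGA}.
\item[(b)] If a product $\Gamma$ of general linear groups acts on an affine scheme $Y$, then $[Y/\Gamma]\to\Spec\cO(Y)^\Gamma$ is an adequate moduli space; if $[Y/\Gamma]$ is a scheme, it is affine. An adequate moduli space morphism is surjective and universally closed, and it identifies two $k$-points exactly when their closures over $k$ meet. In characteristic zero it is a good moduli space. See \cite[Main Theorem, Theorems 4.3.1 and 9.1.4, Section 5.1]{Alp} and \cite{Ses}.
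\item[(c)] The stack of Gieseker-semistable sheaves with fixed Hilbert polynomial on $\PP^N_\Z$ has an adequate moduli space which is projective over $\Z$, namely the GIT quotient of \cite[Theorem 4.1]{LanB}.
\item[(d)] A morphism of finite type between noetherian stacks is universally closed if and only if it satisfies the existence part of the valuative criterion for DVRs, where extensions of DVRs are allowed \cite[Chapter 7]{LMB}, \cite[Appendix A]{AHLH}.
\end{enumerate}

Replacing the polarization by a power, and rescaling $P$ accordingly, does not change our stacks. We may therefore assume that locally on $S$ it is induced by an embedding $X\subset\PP^N_S$, with $N$ fixed. We put
\[
\cM:=\Cohs^{\mu ss}_{X,P},\qquad \cX:=\Cohs^{\mu ss}_{\PP^N_\Z,P}.
\]
Locally on $S$, the stack $\cM$ is a closed substack of $\cX_S$. Most of the work will be done on $\cX$.

Let $R$ be a DVR with uniformizer $\varpi$ and quotient field $K$. A \emph{model} of $E_K\in\cX(K)$ is an object of $\cX(R)$ with generic fibre $E_K$. The next two lemmas are variants of results of Langton \cite{Langton}.

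\begin{lem}\label{lem:models}
Let $G_{1,K},\dots,G_{m,K}$ be the Harder--Narasimhan factors of $E_K\in\cX(K)$ for Gieseker-semistability. After an extension of $R$, they extend to flat families $G_i$ of Gieseker-semistable sheaves, and $E_K$ has a model with special fibre $\bigoplus_iG_i/\varpi G_i$. In particular $\cX$ is universally closed over $\Z$, and $\cM$ is universally closed over $S$.
\end{lem}
\begin{proof}
The $G_i$ exist by (b), (c) and (d), and they all have slope $\mu(E_K)$. If $F$ and $G$ are $R$-flat sheaves, then $\Ext^1(G_K,F_K)=\Ext^1(G,F)\otimes_RK$. Multiplying an extension class over $K$ by a power of $\varpi$ does not change its middle term, so we may assume that the class comes from $\varpi\Ext^1(G,F)$. The corresponding extension over $R$ splits on the special fibre. Induction on $m$ gives the model.
\end{proof}

\begin{lem}\label{lem:link}
Any two models $E,E'$ of $E_K$ are joined by a finite chain of models, isomorphic to subsheaves of $E$, in which any two consecutive special fibres have filtrations with the same slope-semistable graded sheaf.
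\end{lem}
\begin{proof}
Put $E_j=E\cap\varpi^jE'$ inside $E_K$. These sheaves are $R$-flat, with $E_j=E$ for $j\ll0$ and $E_j\cong E'$ for $j\gg0$. We have $\varpi E_j\subset E_{j+1}\subset E_j$, and
\[
A_j:=E_{j+1}/\varpi E_j\subset E/\varpi E,\qquad B_j:=E_j/E_{j+1}\subset\varpi^jE'/\varpi^{j+1}E'.
\]
Hence every nonzero subsheaf of $A_j\oplus B_j$ has dimension $d$ and slope at most $\mu(E_K)$. There are exact sequences
\[
0\to A_j\to E_j/\varpi E_j\to B_j\to0,\qquad 0\to B_j\to E_{j+1}/\varpi E_{j+1}\to A_j\to0 .
\]
The two middle terms and $A_j\oplus B_j$ have Hilbert polynomial $P$, so all three are slope-semistable.
\end{proof}

We also need a finiteness statement; compare the equivariant d\'evissage in \cite[Section 5]{Pav}.

\begin{lem}\label{lem:finite}
Let $A$ be a noetherian Nagata ring, and let $\cZ$ be an algebraic stack with affine diagonal, of finite type and universally closed over $A$. Then $H^0(\cZ,F)$ is a finite $A$-module for every coherent sheaf $F$.
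\end{lem}
\begin{proof}
By noetherian induction we may assume the statement for all closed substacks other than $\cZ$. If $\cZ$ is not integral, there are nonzero ideals $I,J$ with $IJ=0$, and we apply the hypothesis to $IF$ and $F/IF$. If $\cZ$ is integral, the hypothesis applies to the torsion of $F$. So let $\cZ$ be integral and $F$ torsion-free.

Choose a smooth morphism $Z\to\cZ$ from an integral affine scheme such that $F|_Z\cong\cO_Z^{n}$. Then $H^0(\cZ,F)\subset\cO(Z)^n$. Let $\overline Z$ be the normalization of a projective closure of $Z$ over $A$; it is projective because $A$ is Nagata. The coordinates of sections of $F$ are rational functions on $\overline Z$, with poles only along the finitely many prime divisors not lying over $Z$.

Let $R$ be the local ring of one of these divisors. By (d) there are an extension of DVRs $R\subset R'$ and a morphism $\Spec R'\to\cZ$ which extends the generic point of $Z$. The pullback of $F$ is a finite $R'$-module, and its image in $\operatorname{Frac}(R')^n$ contains $H^0(\cZ,F)$. So the pole orders are bounded. Thus $H^0(\cZ,F)\subset H^0(\overline Z,\cO(\Sigma))^n$ for some Weil divisor $\Sigma$, and this is a finite $A$-module.
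\end{proof}

\section{Restriction to curves}\label{sec:restriction}

Restriction theorems for slope-stability go back to Mehta and Ramanathan \cite{MR}; see \cite{LanA} for effective versions and \cite[Section 3]{Pav} for pure sheaves over $\C$. We need a version which is uniform over $\Z$. Following \cite{Pav} we project to $\PP^d$, and then argue directly with polynomials.

Let $E$ be a pure $d$-dimensional sheaf on $\PP^N_k$, and let $\pi:\PP^N\dashrightarrow\PP^d$ be a linear projection whose centre misses $\Supp E$. Then $V=\pi_*E$ is torsion-free of rank $r(E)$, with the same Hilbert polynomial and regularity as $E$, and $\pi_*(E^H)=V^{\vee\vee}$. The remaining $N-d$ coordinates act by maps $\phi_j:V\to V(1)$. Subsheaves of $E$ correspond to subsheaves of $V$ which are invariant under the $\phi_j$, and morphisms correspond to morphisms commuting with the $\phi_j$.

Let $r$ be the multiplicity determined by $P$. Call a sheaf \emph{relevant} if it is a reflexive geometric point of $\cX$, or the hull of a Seshadri factor of a geometric point of $\cX$. By (a) and Grothendieck's Lemma \cite[Lemme 2.5]{Gro}, the Seshadri factors form a bounded family over $\Z$. Hence so do their direct images, and the duals and double duals of these. We can thus fix $c\ge1$ such that $V=\pi_*E$ and $V^\vee$ are $c$-regular for all $k$, all relevant $E$ and all $\pi$. This gives exact sequences
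\begin{equation}\label{eq:pres}
\cO(-c-1)^{\oplus n_1}\to\cO(-c)^{\oplus n_0}\to V\to0,\qquad
0\to V\to\cO(c)^{\oplus n}\to\cO(c+1)^{\oplus n'},
\end{equation}
the second being dual to a presentation of $V^\vee$. Next we fix positive integers $a,t$ with
\begin{equation}\label{eq:at}
a>16r^3c^2,\qquad 2r(t+1)\le a,\qquad \binom{t+d}{d}>2rc\,a^{d-1}.
\end{equation}
One can take $a$ large and $t=\lfloor a/(2r)\rfloor-1$.

Let $C\subset\PP^d$ be a smooth complete intersection curve defined by forms $f_1,\dots,f_{d-1}$ of degree $a$. Recall that
\begin{equation}\label{eq:normal}
H^0(\PP^d,\cO(j))\to H^0(C,\cO_C(j))\quad\text{is bijective for }j<a.
\end{equation}
We say that $(\pi,C)$ is \emph{adapted} to $E$ if the centre of $\pi$ misses $\Supp E$ and $\pi_*E$ is locally free along $C$. A general pair is adapted to any given finite set of pure $d$-dimensional sheaves. For an adapted pair we put
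\[
E_C:=E/(f_1,\dots,f_{d-1})E .
\]
This is a pure one-dimensional sheaf on $\PP^N$ with $\pi_*E_C=V|_C$. Its multiplicity is $a^{d-1}r(E)$ and its slope is $\mu(E)-a(d-1)/2$.

\begin{prop}\label{prop:restriction}
Let $E,E'$ be relevant, and let $(\pi,C)$ be adapted to both.
\begin{enumerate}
\item The map $\Hom(E,E')\to\Hom(E_C,E'_C)$ is bijective.
\item If $E$ is slope-stable, then $E_C$ is stable.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The sequences \eqref{eq:pres} remain exact on $C$. Use the first for $V$ and the second for $V'=\pi_*E'$. For $j=0,1$ they express $\Hom(V,V'(j))$ as the kernel of a linear map between spaces of matrices of forms of degree at most $2c+2<a$, and likewise on $C$. By \eqref{eq:normal}, $\Hom(V,V'(j))=\Hom(V|_C,V'(j)|_C)$. So a morphism on $C$ lifts uniquely, and the lift commutes with the maps $\phi_1,\dots,\phi_{N-d}$ if its restriction does.

(2) Suppose that $F_C\subset V|_C$ is an invariant subbundle of rank $s$, with $0<s<\rk V$, such that
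\begin{equation}\label{eq:destab}
\frac{\deg F_C}{a^{d-1}}\ \ge\ \frac{s\deg V}{\rk V}\ \ge\ -sc .
\end{equation}
The second inequality holds because $V(c)$ is globally generated.

We first extend $F_C$ to $\PP^d$. Some coordinate projection $\cO(c)^{\oplus n}\to\cO(c)^{\oplus s}$ is injective on $F_C$. The determinant of $F_C\to\cO_C(c)^{\oplus s}$ vanishes on a divisor of degree at most $2rc\,a^{d-1}$. By \eqref{eq:at} there is a nonzero form $g$ of degree $t$ vanishing on this divisor, and $g|_C\ne0$ by \eqref{eq:normal}. As $g$ annihilates the cokernel, it gives generically independent sections $\sigma_1,\dots,\sigma_s$ of $F_C(t-c)$. By \eqref{eq:pres} and \eqref{eq:normal} these lift to sections of $V(t-c)$, which we regard as vectors of $n$ forms of degree $t$. Let $F\subset V$ be the saturated subsheaf of rank $s$ which they span.

The maximal minors of each matrix $(\sigma_1,\dots,\sigma_s,\phi_j\sigma_i)$ vanish on $C$ and have degree $(s+1)t+1<a$. Hence they are zero, and $F$ is invariant. As $E$ is slope-stable,
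\begin{equation}\label{eq:stab}
e:=\deg F\le\frac{s\deg V}{\rk V}-\frac1r .
\end{equation}

We now compare degrees. Since $F$ is saturated in $\cO(c)^{\oplus n}$, the Pl\"ucker map $\cO(e)=\det F\to\bigwedge^s(\cO(c)^{\oplus n})$ is given by forms of degree $b=sc-e$ without common factor. They are the maximal minors of $(\sigma_1,\dots,\sigma_s)$ divided by their greatest common divisor. So $b\le st\le a/2$, and they cut out a finite subscheme $Z\subset C$. On $C$ the Pl\"ucker map takes values in the line subbundle $\det F_C$, whence $\deg F_C=e\,a^{d-1}+\deg Z$.

We claim that $\deg Z\le b^2a^{d-2}$. This is clear if $b=0$. Otherwise two general linear combinations of the Pl\"ucker forms define a complete intersection $Y$ of codimension two with $Y\cap C$ finite. The forms $f_i$ have a finite common zero set on $Y$, so $d-2$ general linear combinations of them cut out a finite subscheme of $Y$. It contains $Z$ and has length $b^2a^{d-2}$ by B\'ezout's theorem. This proves the claim, and gives
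\begin{equation}\label{eq:compare}
\frac{\deg F_C}{a^{d-1}}\le e+\frac{b^2}{a}.
\end{equation}
From \eqref{eq:destab}, \eqref{eq:compare} and $b\le a/2$ we get $-sc\le sc-b/2$, so $b\le4rc$. Now \eqref{eq:destab}, \eqref{eq:stab} and \eqref{eq:compare} give $1/r\le16r^2c^2/a$, which contradicts \eqref{eq:at}.
\end{proof}

\subsection{Kronecker modules}
Let $Q(m)=e_0(m+\nu)$ be the Hilbert polynomial of $E_C$ for $E\in\cX(k)$; it depends only on $P$ and $a$. Let $\cC_k$ be the category of semistable one-dimensional sheaves on $\PP^N_k$ of slope $\nu$ and multiplicity at most $e_0$. For integers $p<q$, a sheaf $G$ defines the Kronecker module
\[
\Psi(G):\quad H^0(G(p))\otimes H^0(\cO(q-p))\to H^0(G(q)).
\]
A Kronecker module $(W_p,W_q)$ is semistable, resp.\ stable, if the ratio $\dim W_p/\dim W_q$ does not increase, resp.\ strictly decreases, on passing to a nonzero proper submodule. Over a fixed field the next lemma is contained in \cite{AK}.

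\begin{lem}\label{lem:Kronecker}
There are $p<q$, independent of $k$, such that all objects of $\cC_k$ are $p$-regular, and $\Psi$ is exact and fully faithful on $\cC_k$ and takes stable sheaves to stable modules.
\end{lem}
\begin{proof}
Up to twist, the semistable one-dimensional sheaves $G$ of multiplicity at most $e_0$ form a bounded family over $\Z$. So there is $c_1\ge0$ such that $H^1(G)=0$ whenever $\mu(G)\ge c_1$. As $h^0(G)\le h^0(G(1))$, all these sheaves satisfy $h^0(G)\le r(G)\max\{\mu(G),c_1+1\}$. Fix $p$ with $p+\nu>c_1+1$. The objects of $\cC_k$ are then $p$-regular, so $\Psi$ is exact, and it is fully faithful by \cite[Theorem 3.4]{AK}.

Let $G\in\cC_k$ be stable, let $0\ne W\subsetneq H^0(G(p))$, and let $G'$ be the image of $W\otimes\cO(-p)\to G$. Then $\dim W<r(G')(p+\nu)$. This is clear if $G'=G$. Otherwise the Harder--Narasimhan factors of $G'$ have slopes less than $\nu$, and we apply the bound above to their twists by $p$. The images and kernels of all these evaluation maps form a bounded family over $\Z$. So finitely many triples $(\dim W,r(G'),\mu(G'))$ occur, and for $q\gg p$ the subspace of $H^0(G(q))$ generated by $W$ has dimension $r(G')(q+\mu(G'))$. For $q$ large we therefore have
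\[
\frac{\dim W}{r(G')(q+\mu(G'))}<\frac{p+\nu}{q+\nu}
\]
in all cases. Since $H^0(G(p))$ generates $H^0(G(q))$, the module $\Psi(G)$ is stable.
\end{proof}

Fix such $p,q$. For $\ell\ge1$, let $D$ be the affine space over $\Z$ of maps
\[
\delta:\cO(p)^{\oplus\ell Q(q)}\to\cO(q)^{\oplus\ell Q(p)}
\]
on $\PP^N$. For a Kronecker module $W$ of dimension $(Q(p),Q(q))$ put
\[
\theta_\delta(W)=\det\big(\delta:W_p^{\oplus\ell Q(q)}\to W_q^{\oplus\ell Q(p)}\big).
\]
This is a semi-invariant of $\Gamma=\GL_{Q(p)}\times\GL_{Q(q)}$, whose weight is the $\ell$-th power of a fixed character. Over each $k$ the $\theta_\delta$ span all semi-invariants of this weight \cite[Theorem 1]{DW}, see also \cite[Section 7]{AK}. Over $\Z$ the graded ring of these semi-invariants is finitely generated, and its $\Proj$ is the GIT quotient of the semistable locus \cite{Ses}. The geometric points of the quotient correspond to the closed orbits in the semistable locus, which are the orbits of direct sums of stable modules \cite{King}. By passing to a Veronese subring generated in degree one, we can therefore fix $\ell>N$ with the following property.
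\begin{enumerate}
\item[$(*)$] For every $k$ and every semistable $W$ over $k$, the polynomial $\delta\mapsto\theta_\delta(W)$ is nonzero, and its class up to scalars determines the Jordan--H\"older factors of $W$.
\end{enumerate}

\section{Openness of the property (SR)}\label{sec:open}

Let $\cE$ be the universal sheaf on $\cX\times\PP^N$. For a Laurent polynomial $u$ in $[\cO(1)]$ put $\lambda(u)=\det R\mathrm{pr}_{\cX*}(\cE\otimes u)$. We define
\begin{equation}\label{eq:u}
\cL=\lambda(u),\qquad u=\ell\,\big(1-[\cO(-a)]\big)^{d-1}\big(Q(p)[\cO(q)]-Q(q)[\cO(p)]\big).
\end{equation}
Let $T$ be the affine space over $\Z$ of tuples $f=(f_1,\dots,f_{d-1})$ of forms of degree $a$ on $\PP^N$. Let $\Omega\subset\cX\times T$ be the locus of pairs $(E,f)$ for which the Koszul complex of $f$ on $E$ is a resolution of $E/(f)E$. It is open, and over it $\cG=\cE/(f)\cE$ is a flat family with Hilbert polynomial $Q$ \cite[11.3.8]{EGA}.

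\begin{lem}\label{lem:codim}
For every $E\in\cX(k)$, the set of $f\in T_k$ with $(E,f)\notin\Omega$ has codimension at least two.
\end{lem}
\begin{proof}
For $i\le d$ let $Z_i$ be the support of $\mathcal{E}xt^{N-i}(E,\cO)$. Since $E$ is pure, $Z_d=\Supp E$ and $\dim Z_i\le i-1$ for $i<d$ \cite[Proposition 1.1.10]{HL}. If $(E,f)\notin\Omega$, the depth sensitivity of the Koszul complex gives a point $y\in\{f=0\}\cap\Supp E$, not necessarily closed, with $\depth E_y\le d-2$. Let $N-i$ be the projective dimension of $E_y$. Then $y\in Z_i$, and $\depth E_y=i-\dim\overline{\{y\}}$ by the Auslander--Buchsbaum formula. So some component $Z$ of some $Z_i$ satisfies
\[
\dim(Z\cap\{f=0\})\ge\max\{0,i-d+2\}.
\]
The incidence variety $I=\{(x,f)\in Z\times T_k: f(x)=0\}$ is irreducible of dimension $\dim T_k+\dim Z-d+1$. If $i<d$, this is at most $\dim T_k+i-d$, so the displayed condition has codimension at least two. If $i=d$, then $\dim I=\dim T_k+1$ and the general fibre of $I\to T_k$ is a curve. The fibre components of dimension at least two then lie in a proper closed subset of $I$, and their image has dimension at most $\dim T_k-2$.
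\end{proof}

Let $D^\circ\subset D$ be the open set of surjective maps $\delta$, and let $\cK$ be the kernel bundle on $D^\circ\times\PP^N$. In each fibre over $\Spec\Z$ the complement of $D^\circ$ has codimension at least $\ell(Q(q)-Q(p))+1-N\ge2$.

Over $\Omega\times D^\circ$ the sheaf $\cG\otimes\cK$ is a flat family of one-dimensional sheaves of Euler characteristic zero. Its derived direct image is locally a map between vector bundles of equal rank in degrees $0$ and $1$. The determinant of this map is a canonical section of the inverse of the determinant of cohomology \cite{KM}. By the Koszul resolution and the sequence defining $\cK$, this line bundle is the pullback of $\cL$.

The complement of $\Omega\times D^\circ$ has codimension at least two in every fibre of the smooth morphism $\cX\times T\times D\to\cX$. Therefore the structure sheaf has depth at least two along it, whatever the singularities of $\cX$, and our section extends uniquely \cite[6.3.1, 5.10.5]{EGA}. We obtain
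\[
\Theta\in H^0(\cX\times T\times D,\cL)=H^0(\cX,\cL)\otimes_\Z\Z[T\times D].
\]

\begin{prop}\label{prop:Phi}
The finitely many coefficients of $\Theta$ generate $\cL$, and define a universally closed morphism $\Phi:\cX\to\bP$ to a projective space over $\Z$. If $E,E'\in\cX(k)$ and $\Phi(E)=\Phi(E')$, then $\gr(E)^H\cong\gr(E')^H$ for any choice of Seshadri graduations.
\end{prop}
\begin{proof}
Let $E_i$ be the factors of a Seshadri filtration of $E$. Choose $(\pi,C)$ adapted to all of them, and regard the equations $f$ of $C$ as forms on $\PP^N$. Then $(E,f)\in\Omega$, and $E_C$ has a filtration with factors $(E_i)_C=(E_i^H)_C$. These are stable of slope $\nu$ by Proposition \ref{prop:restriction}(2). So $E_C\in\cC_k$, and $\Psi(E_C)$ is semistable with Jordan--H\"older factors $\Psi((E_i^H)_C)$ by Lemma \ref{lem:Kronecker}.

Since $E_C$ is $p$-regular, the map whose determinant is $\theta_\delta(\Psi(E_C))$ computes the cohomology of $E_C\otimes\cK$ over $D_k^\circ$. Thus $\Theta(E,f,\delta)$ and $\theta_\delta(\Psi(E_C))$, as functions of $\delta$, differ by a unit on $D^\circ_k$. Such a unit is constant. By $(*)$ the coefficients of $\Theta$ do not all vanish at $E$, so $\Phi$ is defined. It is universally closed by Lemma \ref{lem:models}, because $\bP$ is separated.

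Now suppose that $\Phi(E)=\Phi(E')$, and take $(\pi,C)$ adapted to the factors $E'_j$ of $E'$ as well. The polynomials $\theta_\delta(\Psi(E_C))$ and $\theta_\delta(\Psi(E'_C))$ are proportional. By $(*)$, after renumbering, $\Psi((E_i^H)_C)\cong\Psi((E_i'^H)_C)$ for all $i$. Lemma \ref{lem:Kronecker} and Proposition \ref{prop:restriction}(1) give $E_i^H\cong E_i'^H$.
\end{proof}

Let $U\subset\bP$ be the complement of the image under $\Phi$ of the non-reflexive locus. It is open, since $\Phi$ is closed.

\begin{cor}\label{cor:open}
A sheaf $E\in\cX(k)$ has property $(SR)$ if and only if $\Phi(E)\in U$. In particular $(SR)$ is an open property. Two sheaves with property $(SR)$ have the same image under $\Phi$ if and only if they are $S$-equivalent.
\end{cor}
\begin{proof}
We have $\Phi(E)=\Phi(\gr(E))$ by Remark \ref{rmk:Rees}. So $\Phi(E)\in U$ implies that $\gr(E)$ is reflexive, and $S$-equivalent sheaves have the same image. Conversely, let $\gr(E)$ be reflexive, and let $E'$ be a sheaf over an algebraically closed extension of $k$ with $\Phi(E')=\Phi(E)$. Then $\gr(E')\subset\gr(E')^H\cong\gr(E)$. Both ends have Hilbert polynomial $P$, so the inclusion is an equality. Thus $E'$ has property $(SR)$ and is $S$-equivalent to $E$. In particular every such $E'$ is reflexive, which means that $\Phi(E)\in U$.
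\end{proof}

\section{Existence of quasi-projective moduli spaces}\label{sec:existence}

Fix $m$ such that all sheaves in $\cX$ are $m$-regular, and let $\Fr\to\cX$ be the $\GL_{P(m)}$-torsor of bases of $H^0(E(m))$. It is an open subscheme of a Quot scheme.

\begin{prop}\label{prop:affine}
The morphism $\Fr\to\bP$ induced by $\Phi$ is affine over $U$.
\end{prop}
\begin{proof}
The image of $\Phi$ is closed. By Corollary \ref{cor:open} it is therefore enough to work near $\Phi(E_0)$, where $E_0\in\cX(k)$ is a direct sum of slope-stable reflexive sheaves. Choose $(\pi,C)$ adapted to $E_0$, and $\delta$ with $\theta_\delta(\Psi((E_0)_C))\ne0$. The triples consisting of a projection, equations of a smooth curve of our type, and a point of $D$ form a smooth $\Z$-scheme. Let $B$ be an affine open subset containing our triple $b_0$.

Let $\cW\subset\cX_B$ be the open substack on which $E$ is reflexive, $(\pi,C)$ is adapted to $E$, the sheaf $E_C$ is semistable and $\theta_\delta(\Psi(E_C))\neq0$. It contains $(E_0,b_0)$. Let $W\to\cW$ be the $\Gamma$-torsor of bases of $H^0(E_C(p))$ and $H^0(E_C(q))$. We obtain an equivariant morphism
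\[
\rho:W\to\Rep,
\]
where $\Rep$ is the affine $B$-scheme of Kronecker modules with bases on which $\theta_\delta$ is invertible.

We claim that $W$ is a separated algebraic space and that $\rho$ is quasi-finite. Over each geometric point of $B$ the functor $E\mapsto\Psi(E_C)$ is fully faithful on the sheaves in $\cW$, by Proposition \ref{prop:restriction}(1) and Lemma \ref{lem:Kronecker}. In particular $\rho$ is injective on geometric points. Consider two objects of $W$ over a noetherian $B$-scheme $Y$, with underlying families $E,E'$. The functor $\underline{\Hom}(E,E')$ is the linear $Y$-scheme associated with a coherent sheaf. It maps linearly to the vector bundle of pairs of linear maps between the components of $\Psi(E_C)$ and $\Psi(E'_C)$. This map is injective on geometric fibres, so it is a closed immersion by Nakayama's lemma. The isomorphisms between the two objects are represented by the closed subscheme of $Y$ on which the identification given by the bases and its inverse both lift to morphisms of sheaves. Hence the diagonal of $W$ is a closed immersion, and the claim follows.

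By Zariski's Main Theorem \cite[Th\'eor\`eme 16.5]{LMB}, the representable, separated and quasi-finite morphism $\cW\to[\Rep/\Gamma]$ is an open immersion followed by a finite morphism. So $W$ is an invariant open subscheme of an affine $\Gamma$-scheme $\overline W$ which is finite over $\Rep$. Let $w_0\in W(k)$ lie over $(E_0,b_0)$. The module $\Psi((E_0)_C)$ is a direct sum of stable modules, so the orbit of $\rho(w_0)$ is closed in $\Rep_k$. Its preimage in $\overline W_k$ is a finite union of orbits of the same dimension, so the orbit of $w_0$ is closed too. By (b), the image of $\overline W\setminus W$ in $\Spec\cO(\overline W)^\Gamma$ is closed and does not contain the image of $w_0$. Thus some invariant function $\eta$ vanishes on $\overline W\setminus W$ but not at $w_0$.

The scheme $W_\eta=\overline W_\eta$ is affine, and $\cW_\eta=[W_\eta/\Gamma]$ is an open neighbourhood of $(E_0,b_0)$ in $\cX_B$. Let $\Fr'\subset\Fr_B$ be its preimage. The product $\Fr'\times_{\cW_\eta}W_\eta$ is a $\GL_{P(m)}$-torsor over $W_\eta$, hence affine, and it is a $\Gamma$-torsor over $\Fr'$. By (b), $\Fr'$ is affine.

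Let $z\in\bP_B$ be the image of $(E_0,b_0)$. By Corollary \ref{cor:open} and Remark \ref{rmk:Rees}, every point of $\Phi_B^{-1}(z)$ specializes to $(E_0,b_0)$, and so lies in $\cW_\eta$. As $\Phi_B$ is closed, $z$ has an affine neighbourhood $U'$ with $\Phi_B^{-1}(U')\subset\cW_\eta$. Then $\Fr\times_{\bP}U'=\Fr'\times_{\bP_B}U'$ is affine. By descent along the smooth morphism $U'\to\bP$, the morphism $\Fr\to\bP$ is affine over a neighbourhood of $\Phi(E_0)$.
\end{proof}

We return to $\cM=\Cohs^{\mu ss}_{X,P}$, with structure morphism $\sigma:\cM\to S$. Formula \eqref{eq:u} defines a line bundle $\cL$ on $\cM$.

\begin{thm}\label{thm:SR}
The $\cO_S$-algebra $\bigoplus_{j\ge0}\sigma_*\cL^{j}$ is of finite type, and its $\Proj$ is a projective $S$-scheme $\Mdet_{X,P}$. There is a surjective morphism $\varphi:\cM\to\Mdet_{X,P}$ with $\varphi_*\cO=\cO$, and $\cL=\varphi^*L$ for a relatively ample line bundle $L$.

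The stack $\Cohs^{(SR)}_{X,P}$ is the preimage of an open subscheme $M^{(SR)}_{X,P}\subset\Mdet_{X,P}$, which is its adequate moduli space. The geometric points of $M^{(SR)}_{X,P}$ are the $S$-equivalence classes of sheaves with property $(SR)$.
\end{thm}
\begin{proof}
Assume first that $S$ is affine and $X\subset\PP^N_S$. Then $\Phi$ induces a universally closed morphism $\Phi_S:\cM\to\bP_S$. By Lemma \ref{lem:finite}, the scheme $M=\Spec_{\bP_S}\Phi_{S*}\cO_\cM$ is finite over $\bP_S$. The morphism $\varphi:\cM\to M$ is universally closed with $\varphi_*\cO=\cO$, hence surjective. Let $L$ be the pullback of $\cO(1)$ to $M$. Then $H^0(\cM,\cL^j)=H^0(M,L^j)$. This proves finite generation and identifies $M$ with $\Mdet_{X,P}$.

Let $M^{(SR)}_{X,P}$ be the preimage of $U$ in $M$. By Corollary \ref{cor:open}, its preimage in $\cM$ is $\Cohs^{(SR)}_{X,P}$. The scheme $\Fr\times_\cX\cM$ is closed in $\Fr_S$, so it is affine over $U_S$ by Proposition \ref{prop:affine}. Over $U_S$ the algebra $\Phi_{S*}\cO_\cM$ is its algebra of invariants. By (b), $M^{(SR)}_{X,P}$ is an adequate moduli space. The description of its points follows from Remark \ref{rmk:Rees} and Corollary \ref{cor:open}.

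The scheme $\Mdet_{X,P}$, the morphism $\varphi$, the bundle $L=\varphi_*\cL$ and the open set $\varphi(\Cohs^{(SR)}_{X,P})$ depend only on $\cM$ and $\cL$. They therefore glue over a general base $S$.
\end{proof}

\begin{cor}\label{cor:PT}
Let $(X,H)$ be a polarized smooth projective variety of dimension $n\ge2$ over $k$, and let $\gamma\in K_{num}(X)$ have positive rank. The stacks $\Cohs^{(SR)}_{X,\gamma}$ and $\Cohs^{(SLF)}_{X,\gamma}$ have quasi-projective adequate moduli spaces. With $h=1-[\cO(-H)]$, a positive power of the determinant line bundle of the class
\[
u_0=-\chi(\gamma\cdot h^n)h^{n-1}+\chi(\gamma\cdot h^{n-1})h^n
\]
descends to an ample line bundle on $M^{(SR)}_{X,\gamma}$.
\end{cor}
\begin{proof}
Fixing $\gamma$ selects an open and closed substack of $\cM$. It is the preimage of an open and closed subscheme, because $\varphi_*\cO=\cO$. A sheaf with property $(SR)$ has a locally free graduation exactly when all sheaves $S$-equivalent to it are locally free. So the $(SLF)$ locus is the preimage of the open set obtained by removing the image of the sheaves which are not locally free.

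In $K(X)$ we have $h^{n+1}=0$. Hence the class $u$ of \eqref{eq:u}, formed with a very ample multiple of $H$, equals $xh^{n-1}+yh^n$ with $x<0$. It satisfies $\chi(\gamma\cdot u)=0$. The same is true of $u_0$, and $\chi(\gamma\cdot h^n)>0$. So $u$ and $u_0$ have a common positive multiple.
\end{proof}

\section{The categorical moduli space}\label{sec:cat}

The stack $\cM$ is not separated, but it satisfies a form of Zariski's connectedness theorem. We need this in order to treat morphisms to non-separated schemes.

\begin{lem}\label{lem:connected}
Let $A$ be a henselian noetherian local ring, and let $\cZ\subset\cX_A$ be a closed substack with closed fibre $\cZ_0$. Every open and closed subset of $\cZ_0$ is the closed fibre of an open and closed subset of $\cZ$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:models} every nonempty closed subset of $\cZ$ meets $\cZ_0$. In particular, two irreducible components which meet do so in $\cZ_0$. It is thus enough to prove that $\cZ_0$ is connected when $\cZ$ is irreducible.

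Let $P_i$ be the Hilbert polynomials of the Gieseker Harder--Narasimhan factors at the generic point of $\cZ$. Let $\cN$ be the product over $A$ of the stacks of Gieseker-semistable sheaves with these polynomials. The factors define a point of $\cN$, since they are compatible with field extension. Let $\cZ'$ be its closure. By Remark \ref{rmk:Rees}, the direct sum morphism $\cN\to\cX_A$ maps $\cZ'$ into $\cZ$.

By (b) and (c) there is a universally closed morphism from $\cN$ to a projective $A$-scheme, such that any two points of a fibre have a common specialization in that fibre. The image $Z'$ of $\cZ'$ is irreducible and proper over $A$. As $A$ is henselian, its closed fibre $Z'_0$ is connected. The map $\cZ'_0\to Z'_0$ is closed and surjective with connected fibres, so $\cZ'_0$ is connected. Its image lies in a single connected component of $\cZ_0$.

Now let $z\in\cZ_0$. Choose a DVR and a family over it which realizes the specialization from the generic point of $\cZ$ to $z$. After extending the DVR, Lemma \ref{lem:models} gives a second model of the generic fibre whose special fibre lies in the image of $\cZ'_0$. Join the two models by the chain of Lemma \ref{lem:link}. All special fibres in the chain belong to $\cZ_0$, and consecutive ones have a common specialization. So $z$ lies in the component found above.
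\end{proof}

Call an $S$-morphism $g:\cM\to Y$ a \emph{contraction} if $Y$ is a proper $S$-scheme, $g$ is surjective and $g_*\cO_\cM=\cO_Y$.

\begin{prop}\label{prop:Stein}
Every $S$-morphism $f:\cM\to Y$ to a scheme of finite type over $S$, separated or not, factors through a contraction.
\end{prop}
\begin{proof}
Let $y\in Y$, and let $A$ be the henselization of $\cO_{Y,y}$. The graph of $f$ gives an immersion
\[
\cM\times_Y\Spec A\to\cM\times_S\Spec A .
\]
The target is closed in $\cX_A$. Let $\cZ$ be the closure of the image. The fibre $f^{-1}(y)$ is open in $\cZ_0$. It is also closed, being the preimage of a rational point of $Y\times_S\Spec\kappa(y)$. By Lemma \ref{lem:connected} it is the closed fibre of an open and closed subset $\cZ_1\subset\cZ$. The points of $\cZ_1$ outside the image of the immersion form a closed set with empty closed fibre, so there are none.

By spreading out we find an affine \'etale neighbourhood $(Y_1,y_1)$ of $y$ and an open and closed substack $\cM_1\subset\cM\times_YY_1$ which contains the fibre over $y_1$ and is closed in $\cM\times_SY_1$. In particular $\cM_1\to Y_1$ is universally closed. By Lemma \ref{lem:finite}, $Y'_1=\Spec H^0(\cM_1,\cO)$ is finite over $Y_1$. The morphism $g_1:\cM_1\to Y_1'$ is universally closed with $g_{1*}\cO=\cO$, hence surjective.

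Let $\overline Y$ be the relative spectrum of the integral closure of $\cO_Y$ in $f_*\cO_\cM$, and let $g:\cM\to\overline Y$ be the induced morphism. Integral closure commutes with \'etale base change \cite[Tag 03GE]{Stacks}. Therefore $Y_1'$ is open and closed in $\overline Y\times_YY_1$, and $g_1$ is the base change of $g$ along the \'etale morphism $Y_1'\to\overline Y$. Let $Y'\subset\overline Y$ be the union of the images of the $Y'_1$, as $y$ varies. It is open and contains the image of $g$. By \'etale descent, $Y'$ is locally of finite type over $S$, and $g:\cM\to Y'$ is surjective and universally closed with $g_*\cO=\cO$. Being the image of $\cM$, the scheme $Y'$ is quasi-compact and universally closed over $S$.

It remains to show that $Y'$ is separated over $S$. Let $R$ be a DVR over $S$, and consider two $S$-morphisms $\Spec R\to Y'$ which agree at the generic point. Since $g$ is surjective and universally closed, after extending $R$ they lift to two models of the same sheaf. By Lemma \ref{lem:link} and Remark \ref{rmk:Rees}, the two special fibres have the same image under $g$. So both morphisms factor through one affine open subset of $Y'$, and hence they agree.
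\end{proof}

\begin{thm}\label{thm:cat}
There is a contraction $\psi:\cM\to\Mcat_{X,P}$ through which every $S$-morphism from $\cM$ to a quasi-separated $S$-scheme factors uniquely. Equivalently, $\Mcat_{X,P}$ corepresents the functor of isomorphism classes of flat families of slope-semistable sheaves with Hilbert polynomial $P$. The induced morphism $\Mcat_{X,P}\to\Mdet_{X,P}$ is an isomorphism over $M^{(SR)}_{X,P}$.
\end{thm}
\begin{proof}
Each contraction $\cM\to Y$ defines a closed subset $|\cM\times_Y\cM|$ of the noetherian space $|\cM\times_S\cM|$. Contractions exist by Theorem \ref{thm:SR}. Choose one, $\psi:\cM\to M$, for which this subset is minimal.

Let $f:\cM\to Y$ be a morphism with $Y$ of finite type over $S$. By Proposition \ref{prop:Stein}, the morphism $(\psi,f):\cM\to M\times_SY$ factors through a contraction $\cM\to M'$. By minimality $|\cM\times_{M'}\cM|=|\cM\times_M\cM|$. So the proper morphism $\tau:M'\to M$ is injective on geometric points, and hence finite. Moreover $\tau_*\cO_{M'}=\psi_*\cO_\cM=\cO_M$, so $\tau$ is an isomorphism. Thus $f$ factors through $\psi$. The factorization is unique because $\psi$ is surjective and $\psi_*\cO=\cO$.

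If $Y$ is only quasi-separated, we replace it by a quasi-compact open subset containing the image of $f$. It is then an inverse limit of $S$-schemes of finite type \cite[Tag 09MV]{Stacks}, and the assertion passes to the limit. We put $\Mcat_{X,P}=M$.

Finally, the morphism $M\to\Mdet_{X,P}$ is proper and pushes $\cO$ forward to $\cO$. Over $M^{(SR)}_{X,P}$ the geometric fibres of $\varphi$ are $S$-equivalence classes, on which $\psi$ is constant by Remark \ref{rmk:Rees}. So over this open set the morphism is injective on geometric points, and it is an isomorphism as before.
\end{proof}

We end by showing that ``proper'' cannot be improved to ``projective''.

\begin{example}\label{ex:K3}
Let $X$ be a complex K3 surface with $\Pic X=\Z H$ and $H^2=8$. Write Mukai vectors as $(r,c_1,s)$, where $s=\chi-r$; the Mukai square is $c_1^2-2rs$. We use the following facts, see \cite[Chapter 6]{HL} and \cite[Theorem 8.1]{Yos}. The vector of a simple sheaf has square at least $-2$. For a primitive vector $w$ of positive rank with $w^2\ge0$, the Gieseker moduli space $M^G(w)$ is a nonempty, connected, smooth projective variety. If $w^2\ge2$, its N\'eron--Severi group is the orthogonal complement of $w$ in the algebraic Mukai lattice, which here has rank two.

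Put
\[
v=(18,3H,1),\qquad v_j=(6j,jH,j-1)\quad(j=1,2,3).
\]
These vectors are primitive, with $v=v_1+v_2$, $v^2=36$, $v_1^2=v_2^2=8$, $v_3^2=0$ and $\langle v_1,v_2\rangle=10$. Let $P$ be the Hilbert polynomial corresponding to $v$.

A slope-stable sheaf of this slope and of rank at most $18$ has vector $(6j,jH,s)$ with $1\le j\le3$. The inequality $8j^2-12js\ge-2$ gives $s\le j-1$. Now consider a slope-semistable sheaf with vector $(6j,jH,s)$, $j\le 3$, and with $m$ Seshadri factors whose colengths in their hulls add up to $l$. Applying the bound to the hulls, we get
\[
s\le j-m-l .
\]
For $v_j$ this forces $m=1$ and $l=0$. Hence there are slope-stable vector bundles $E_j$ with vector $v_j$. For $v$ it gives $m+l\le2$, so every sheaf in $\cM$ is slope-stable or has property $(SR)$.

These two open substacks have good moduli spaces, namely an open subscheme $M^s\subset M^G(v)$ and the scheme $M^{(SR)}_{X,P}$. Their intersection consists of the stable bundles and is saturated in both. Gluing gives a scheme which is a good moduli space for $\cM$. By the universal property of good moduli spaces it is $\Mcat_{X,P}$. In particular the natural morphism $M^G(v)\to\Mcat_{X,P}$ is injective on $M^s$.

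We exhibit two curves in $M^G(v)$. In a non-split extension $0\to E_1\to E\to E_2\to0$, the only nonzero proper saturated subsheaf of the same slope is $E_1$. Since $\chi(E_1)/6=1<19/18=\chi(E)/18$, the sheaf $E$ is Gieseker-stable. These extensions give an injective morphism $\PP^9\to M^G(v)$. Let $\Lambda_1$ be the image of a line. Its points are $S$-equivalent, so it is contracted in $\Mcat_{X,P}$. Next, for a fixed $x\in X$, the kernels of the surjections $E_3\to\cO_x$ give an injective morphism $\PP^{17}\to M^s$. Let $\Lambda_2$ be the image of a line. It is not contracted in $\Mcat_{X,P}$.

Let $L'$ be the pullback of $L$ under $M^G(v)\to\Mdet_{X,P}$. Clearly $L'\cdot\Lambda_1=0$. The second family is the kernel of $E_3\boxtimes\cO\to\cO_x\boxtimes\cO(1)$ and $u$ has rank zero, so $L'\cdot\Lambda_2=0$ as well. The curve $\Lambda_1$ maps into $M^{(SR)}_{X,P}$ and $\Lambda_2$ does not. So the morphism is not constant, and $L'$ is not numerically trivial. As $M^G(v)$ has Picard number two, $\Lambda_1$ and $\Lambda_2$ are numerically proportional.

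Every line bundle on $\Mcat_{X,P}$ has degree zero on $\Lambda_1$, and therefore on $\Lambda_2$. Since $\Lambda_2$ is not contracted, the proper scheme $\Mcat_{X,P}=M^s\cup M^{(SR)}_{X,P}$ carries no ample line bundle.
\end{example}

\end{document}
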